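\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\swapnumbers \numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}

\begin{document}

\title[On the size of $h$-cobordisms]{On the size of $h$-cobordisms between simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $n\ge 6$ there are pairs of diffeomorphic simply connected manifolds of bounded geometry and volume at most $V$ such that all $h$-cobordisms of bounded geometry between them have volume exponential in $V$. The same holds for the number of simplices, with no restriction on the local geometry of the $h$-cobordism.

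We also construct diffeomorphic pairs for which every cobordism of polynomial size has at least $cV/(\log V)^2$ handles.
\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

Gromov's filling problem asks how complicated a manifold with a prescribed boundary has to be \cite{G1}, \cite{G2}. Complexity can be measured by the volume of a metric of bounded geometry, by the number of simplices, or, more crudely, by the number of handles. Gromov conjectured that a null-cobordant manifold of volume $V$ has a filling of volume $O(V)$. Polynomial bounds were found in \cite{CT} for 3-manifolds and in \cite{CDMW} for all dimensions. The appendix to \cite{CDMW} gives the bound $O(V^{1+\epsilon})$, and \cite{MW} gives the same bound for triangulations of bounded degree. Thus, cobordant manifolds can be joined by a cobordism which is not much larger than they are.

Cobordism was taken up in \cite{CDMW} as a first example, hoped to be typical, of a geometric problem whose reduction to algebra leads to a solution of low complexity. The next such problem is the classification of simply connected manifolds by surgery, where the solution is an $h$-cobordism. Hence the question: {\em can two $h$-cobordant simply connected manifolds always be joined by an $h$-cobordism of polynomial size?}

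There is no evident logical obstruction. Simply connected manifolds of dimension at least 5 can be classified algorithmically \cite{NW}, by means of \cite{GS}. The non-recursive lower bounds for the number of moves between triangulations of a sphere \cite{N} do not apply, since a sequence of moves certifies simple connectivity and an $h$-cobordism does not. The best lower bound that we know in the literature is due to Manin and Weinberger \cite{MW}, who raised the problem of filling spheres by disks. They constructed triangulations of $S^{8m-1}$ of bounded degree with $V$ simplices such that every filling by a disk of bounded degree has at least $cV^2$ simplices.

Their argument estimates a Pontryagin number by the volume. So it needs a cobordism of dimension divisible by 4, and it needs a bound on the local geometry. The next proposition shows that without the latter bound spheres give nothing.

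\begin{prop}\label{spheres}
Any two PL triangulations of $S^n$ with at most $V$ simplices are the ends of a triangulated $h$-cobordism with at most $C(n)V$ simplices.
\end{prop}
\begin{proof}
The cone over each triangulation is a PL ball. Subdivide one of its top simplices relative to the boundary so that a smaller $(n+1)$-simplex appears in the interior, and delete the interior of that simplex. What remains is PL homeomorphic to $S^n\times[0,1]$. Glue the two cylinders along the new boundary spheres.
\end{proof}

In this paper we answer the above question in the negative in all dimensions $n\ge 6$. The size of an $h$-cobordism has to be exponential in general (Corollary~\ref{exp}), both for the volume and for arbitrary triangulations. This follows from a lower bound for all cobordisms with few handles (Theorem~\ref{main1}). It also follows that the volume and the number of handles cannot be minimized together: there are diffeomorphic manifolds such that every cobordism of polynomial size between them has an almost linear number of handles (Corollary~\ref{handles}). In these examples the second Betti number grows with the volume. A different construction gives the exponential bound for $h$-cobordisms with $b_2=3$ (Theorem~\ref{main2}).

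We prove no upper bounds. Our manifolds are not spheres, and our results decide neither the disk problem of \cite{MW} nor Gromov's linear conjecture.

The proofs use cubic forms with small coefficients which are equivalent over $\Z$, but only by means of doubly exponential matrices. Equations were encoded in cup products before, in undecidability proofs such as \cite{CKMVW}. Repeated squaring is a standard source of quadratic systems with doubly exponential solutions. We apply it to a unit of $\Z[\sqrt2]$, so that the large solution appears with no change in the diffeomorphism type. The arithmetic in Section~\ref{three} is a variant of the examples of Lagarias \cite{La} of Pell equations whose solutions are exponentially long.

\section{Cycles of bounded norm}

A closed Riemannian manifold has {\em bounded geometry} if its sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least 1. For a compact manifold $W$ with boundary we require that the 1-neighborhood of $\partial W$ be a metric product and that $\widehat W=W\cup(\partial W\times[0,\infty))$ satisfy the same two bounds.

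A closed $n$-manifold $M$ of bounded geometry has a smooth triangulation with at most $C(n)\vol(M)$ simplices which is $C(n)$-bi-Lipschitz to $M$ when all simplices are taken to be regular with unit edges \cite{BDG}. We fix one such triangulation for every $M$.

\begin{defin}
Let $M$ and $M'$ be closed $n$-manifolds of bounded geometry. A {\em cobordism} $W$ between them is either of the following:
\begin{itemize}
\item a compact Riemannian manifold of bounded geometry whose boundary is isometric to $M\sqcup M'$; then $\size(W)$ is its volume;
\item a compact triangulated manifold whose boundary is $M\sqcup M'$ with the fixed triangulations; then $\size(W)$ is the number of its simplices.
\end{itemize}
We denote by $\beta(W)$ the larger of the total dimensions of $H^*(W,M;\Q)$ and $H^*(W,M';\Q)$.
\end{defin}

Every handle decomposition of $W$ relative to $M$ has at least $\beta(W)$ handles, and $\beta(W)=0$ for an $h$-cobordism. By the exact sequence of a pair, the restriction of the rational cohomology of $W$ to either end has kernel and cokernel of dimension at most $\beta(W)$.

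The {\em norm} of a simplicial chain is the sum of the absolute values of its coefficients.

\begin{prop}\label{nerve}
For every cobordism $W$ there is a homotopy equivalence $W\to P$ to a simplicial complex with at most $C(n)\size(W)$ simplices such that the image of every $\lambda$-Lipschitz map $S^2\to\partial W$ is homologous in $P$ to an integral simplicial cycle of norm at most $C(n,\lambda)$.
\end{prop}
\begin{proof}
If $W$ is triangulated, we take $P=W$ and use simplicial approximation in $\partial W$.

In the Riemannian case we take a maximal $1/8$-separated subset of $W$ and the open $1/4$-balls in $\widehat W$ centered at its points. These balls are convex, so their nerve $P$ is homotopy equivalent to their union. The union deformation retracts to $W$ along the rays of $\partial W\times[0,\infty)$. By volume comparison there are at most $C(n)\vol(W)$ balls, and each of them meets at most $C(n)$ others. This bounds the number of simplices. The cover of $W$ has Lebesgue number at least $1/8$. Therefore a triangulation of $S^2$ which depends only on $\lambda$ suffices for a simplicial approximation of the composition $S^2\to W\to P$.
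\end{proof}

The following lemma is a version of the usual determinant bound for the homology of a finite complex (compare \cite{So}).

\begin{lem}\label{pencil}
Let $P$ be a simplicial complex with $T$ simplices. Let $c_1,\dots,c_p$, $a_1,\dots,a_s$, $z_1,\dots,z_s$ be integral 2-cycles in $P$ of norm at most $\Lambda$, $\Lambda\ge1$. Let $S\subset H^2(P;\C)$ be the annihilator of the $c_i$, and let $\alpha,\zeta:S\to\C^s$ be the evaluations on the $a_j$ and on the $z_j$. If $\theta$ is a nonzero integer with
$$\rank(\alpha-\theta\zeta)<\rank\zeta,$$
then $|\theta|\le 4^T(2\Lambda)^{p+s}$.
\end{lem}
\begin{proof}
Consider the matrix $B(t)$ with columns indexed by the 2-simplices whose rows are the boundaries of the 3-simplices, the chains $c_i$, and the chains $a_j-tz_j$. Its kernel consists of the cocycles with cohomology class in $\ker(\alpha-t\zeta)$. For all but finitely many $t$ we have $\rank(\alpha-t\zeta)\ge\rank\zeta$. Hence the rank of $B(\theta)$ is less than the generic rank of $B(t)$, and some minor $\Delta(t)\in\Z[t]$ is a nonzero polynomial with $\Delta(\theta)=0$.

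The absolute value of a determinant does not exceed the product of the norms of its rows. Thus $|\Delta(t)|\le 4^T(2\Lambda)^{p+s}$ on the circle $|t|=1$, and the coefficients of $\Delta$ satisfy the same bound. The integer $\theta$ divides the lowest nonzero coefficient.
\end{proof}

\section{Manifolds with a given cubic form}

We need the uniqueness part of Wall's classification of 6-manifolds.

\begin{thm}[\cite{W}]\label{wall}
Let $M$ and $M'$ be closed oriented simply connected smooth spin 6-manifolds with torsion free homology, with $H^3=0$, and with $p_1=0$. If there is an isomorphism $H^2(M;\Z)\to H^2(M';\Z)$ that preserves the cubic form $v\mapsto\langle v^3,[M]\rangle$, then $M$ and $M'$ are diffeomorphic.
\end{thm}

\begin{defin}
A {\em system} in ordered variables $\xi_1,\dots,\xi_m$ consists of a homogeneous cubic polynomial $F\in\Z[\xi_1,\dots,\xi_m]$ and linear forms $\ell_1,\dots,\ell_s$ that are part of a basis of $\Hom(\Z^m,\Z)$. Its {\em lattice} is $H=\bigcap\ker\ell_j$. The system has {\em width at most $D$} if all its coefficients are at most $D$ in absolute value and any two variables that occur in the same monomial of $F$, or in the same $\ell_j$, have indices differing by at most $D$.
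\end{defin}

We regard $F$ as a function on $H$ and denote by $dF_v$ and $d^2F_v$ its differential and its Hessian at $v$.

\begin{prop}\label{realize}
For $n\ge6$ and every $D$ there is a constant $C$ such that to each system of width at most $D$ in $m$ variables one can assign a closed simply connected $n$-manifold $M$ of bounded geometry with the following properties:

(1) $\vol(M)\le Cm$;

(2) $H^2(M;\Z)=H$, and each coordinate $\xi_i:H\to\Z$ is the evaluation on a $C$-Lipschitz map $S^2\to M$;

(3) there is a monomorphism $\iota:\Hom(H,\Q)\to H^4(M;\Q)$ such that $vw=\iota(d^2F_v(w,\cdot))$ for all $v,w\in H$;

(4) the diffeomorphism type of $M$ depends only on $n$ and on the isomorphism class of $(H,F|_H)$.
\end{prop}
\begin{proof}
First let $n=6$. We write $F$ as a sum of terms $\pm\xi_a\xi_b\xi_c$, with repetitions. Take a copy of $S^2\times S^4$ for every variable and a copy of $\pm S^2\times S^2\times S^2$ for every term. Let $Y$ be their connected sum, arranged in a row according to the least index of a variable involved. Let $X_i\in H_2(Y)$ be the class of the 2-sphere that corresponds to $\xi_i$. For a term $\pm\xi_a\xi_b\xi_c$ let $A_1,A_2,A_3$ be the classes of the three factors. The classes
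$$A_1-X_a,\quad A_2-X_b,\quad A_3-X_c\quad\text{and}\quad\ell_j(X_1,\dots,X_m),$$
taken for all terms and all $j$, are part of a basis of $H_2(Y)$. We represent them by disjoint embedded 2-spheres. Their normal bundles are trivial, since $Y$ is stably parallelizable. Let $M$ be the result of surgery on these spheres and let $Q$ be the trace.

Up to homotopy, $Q$ is obtained from $Y$ by attaching 3-cells and from $M$ by attaching 4-cells. Hence $M$ is simply connected, $H_2(M)=H_2(Q)$ is free, and $H^2(M)=H^2(Q)$ is the annihilator in $H^2(Y)$ of the above classes. Evaluation on the $X_i$ identifies this annihilator with $H$. By Poincar\'e duality the homology of $M$ is torsion free. Each surgery lowers $b_2$ and $b_4$ by 1 and the Euler characteristic by 2. Therefore $H^3(M)=0$. Since $H^2(Q;\Z_2)\to H^2(Y;\Z_2)$ is injective, $Q$ and $M$ are spin. For $v\in H^2(Q)$ the classes $v^3$ and $p_1v$ take the same values on $M$ as on $Y$, namely $6F(v)$ and $0$. Thus $p_1(M)=0$, and (4) follows from Theorem~\ref{wall}. Polarization gives $\langle vww',[M]\rangle=d^2F_v(w,w')$, which is (3).

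Now we make the choices uniform. Give $Y$ a metric assembled from fixed metrics on the punctured summands. Add the classes $X_i$ to the above list. Every class in the list is supported in a bounded number of consecutive summands, and every summand meets a bounded number of these supports. So we can divide the list into a bounded number of families, each with pairwise disjoint supports. We choose the spheres family by family. By general position each sphere can be embedded in its supporting segment away from the earlier spheres. We let this choice depend only on the segment, the class, and the earlier spheres that meet the segment. By induction on the families, only finitely many local configurations occur for a given $D$. Hence the spheres have disjoint tubular neighborhoods of a uniform radius, and the metrics on the surgered neighborhoods can be taken from a finite list. After rescaling by a constant, $M$ has bounded geometry and satisfies (1). The spheres that represent the $X_i$ are untouched by the surgeries and give (2).

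For $n\ge7$ we remove from this 6-manifold an open ball of fixed size, away from the spheres $X_i$, and denote the complement by $M^\circ$. We put
$$M=\partial(M^\circ\times D^{n-5})=(M^\circ\times S^{n-6})\cup(S^5\times D^{n-5}).$$
This manifold is simply connected, and the projection $M\to M^\circ$ induces an isomorphism on $H^2$ by the Mayer--Vietoris sequence. The projection has a section, so it is injective on $H^4$. We use the product metric outside a piece of fixed size and rescale once more. Then (1)--(4) follow from the case $n=6$.
\end{proof}

We call the spheres in (2) the {\em coordinate spheres}. For a space $X$ and $v\in H^2(X;\C)$ we denote by $\rho_X(v)$ the rank of the multiplication by $v$ from $H^2(X;\C)$ to $H^4(X;\C)$. Since $d^2F_v(v,\cdot)=2\,dF_v$, property (3) implies the following.

\begin{cor}\label{critical}
For $v\in H^2(M;\C)$ we have $\rho_M(v)=\rank d^2F_v$, and $v^2=0$ if and only if $v$ is a critical point of $F$ on $H\otimes\C$.
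\end{cor}

\section{Two equivalent cubic forms}

Let $R=\Z[\sqrt2]$ and let $\varepsilon=1+\sqrt2$, a unit of $R$. We write $x=a(x)+b(x)\sqrt2$ for $x\in R$ and extend the coordinates $a,b$ linearly to $R\otimes\C\cong\C\times\C$. The integers $a_j=a(\varepsilon^j)$ satisfy $a_0=a_1=1$, $a_{j+1}=2a_j+a_{j-1}$, and $|a_{-j}|=|a_j|$. Therefore
\begin{equation}\label{growth}
|a(\varepsilon^j)|\ge2^{|j|-1}.
\end{equation}

We fix $k\ge2$ and consider the lattice $G=\Z\oplus R^k\oplus R^k$ of rank $4k+1$ with elements $(z,x,y)$. For $u\in\{1,\varepsilon\}$ we define quadratic maps $q_i:G\to R$ by
$$q_1=zx_1-uz^2,\qquad q_i=zx_i-x_{i-1}^2\quad(2\le i\le k),$$
and an integral cubic form on $G$ by
$$F_u=\sum_{i=1}^k b(y_iq_i).$$
Let $e\in G$ be the point with $z=1$, all $x_i=1$, and $y=0$. Let $\theta=a(\varepsilon^{2^{k-1}})$.

\begin{prop}\label{forms}
(1) The forms $F_1$ and $F_\varepsilon$ are equivalent over $\Z$.

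(2) The point $e$ is critical for $F_1$, and the Hessian of $F_1$ at $e$ has rank $4k$.

(3) Let $(z,x,y)\in G\otimes\C$ be a critical point of $F_\varepsilon$. If $z\ne0$, then $a(x_k)=\theta z$. If $z=0$, then the Hessian of $F_\varepsilon$ at this point has rank at most $2k+2$.
\end{prop}
\begin{proof}
(1) The substitution $x_i\mapsto\varepsilon^{2^{i-1}}x_i$, $y_i\mapsto\varepsilon^{-2^{i-1}}y_i$ is an automorphism of $G$. It turns the map $q_i$ defined for $u=\varepsilon$ into $\varepsilon^{2^{i-1}}$ times the map $q_i$ defined for $u=1$. Hence it turns $F_\varepsilon$ into $F_1$.

(2) The pairing $b(yx)$ on $R$ is nondegenerate. We use it to identify the derivative of $F_u$ in $y$ with $q=(q_1,\dots,q_k)$. Then, with respect to the two groups of variables $(z,x)$ and $y$, the Hessian has the form
$$\begin{pmatrix}U&(dq)^t\\ dq&0\end{pmatrix},$$
where $U$ is a square matrix of order $2k+1$ which is linear in $y$. At $e$ we have $q=0$ and $y=0$. So $e$ is critical and $U=0$. The derivative of $q$ in $x$ is block triangular with identity blocks on the diagonal. Thus $dq$ has rank $2k$ and the Hessian has rank $4k$.

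(3) At a critical point all $q_i$ vanish. If $z\ne0$, then $x_i=\varepsilon^{2^{i-1}}z$ by induction. If $z=0$, then $x_1=\dots=x_{k-1}=0$, since $R\otimes\C$ has no nilpotents. In this case all partial derivatives of $q$ vanish, except possibly the one in $z$. So the lower block row of the Hessian has rank at most 1. The upper block row consists of $2k+1$ rows.
\end{proof}

\section{Cobordisms with few handles}

\begin{thm}\label{main1}
For every $n\ge6$ there are $C,c>0$ with the following property. For all integers $r\ge1$ and $k\ge2$ there are diffeomorphic closed simply connected $n$-manifolds $M$, $M'$ of bounded geometry and volume at most $Crk$ such that every cobordism $W$ between them with $\beta(W)\le r/20$ satisfies
$$\size(W)\ge c\,2^k.$$
\end{thm}
\begin{proof}
Replace the variable $z$ in $q_i$ by a new variable $z_i$, add the linear forms $z_{i+1}-z_i$, and order the integer variables according to the index $i$. This presents $(G,F_u)$ by a system in $5k$ variables whose width is bounded by an absolute constant. We write $r$ copies of this system one after another and add up their cubic polynomials. Let $M$ and $M'$ be the manifolds given by Proposition~\ref{realize} for $u=1$ and $u=\varepsilon$ respectively. They have volume at most $Crk$, and they are diffeomorphic by Proposition~\ref{forms}(1).

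Both manifolds have $H^2=G^r$. Let $e_j\in H^2(M)$ be the copy of $e$ in the $j$th summand and let $E\subset H^2(M;\C)$ be the span of $e_1,\dots,e_r$. By Corollary~\ref{critical} and Proposition~\ref{forms}(2), all classes in $E$ have square zero, and
\begin{equation}\label{rank1}
\rho_M\Big(\sum t_je_j\Big)=4k\cdot\#\{j\mid t_j\ne0\}.
\end{equation}

Let $W$ be a cobordism with $\beta=\beta(W)\le r/20$. For $v\in H^2(W;\C)$ we have
\begin{equation}\label{rank2}
\rho_M(v|_M)\le\rho_W(v)+\beta\le\rho_{M'}(v|_{M'})+2\beta.
\end{equation}
The first inequality comes from the bound on the cokernel of $H^2(W)\to H^2(M)$, and the second from the bound on the kernel of $H^4(W)\to H^4(M')$.

Consider the vector space
$$S=\{v\in H^2(W;\C)\mid v|_M\in E\}$$
and let $d=\dim S$. The restriction $S\to E$ has rank at least $r-\beta$. For $v\in S$ the class $v^2$ lies in the kernel of $H^4(W;\C)\to H^4(M;\C)$. Hence the cone $\{v\in S\mid v^2=0\}$ is defined by at most $\beta$ equations. We fix an irreducible component $\Sigma$ of this cone. It is a cone of dimension at least $d-\beta$.

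For $v\in S$ let $\zeta_j(v)$ and $\alpha_j(v)$ be the coordinates $z$ and $a(x_k)$ of the $j$th component of $v|_{M'}$. Let $J$ be the set of all $j$ such that $\zeta_j$ does not vanish identically on $\Sigma$, and put
$$\zeta=(\zeta_j)_{j\in J},\quad\alpha=(\alpha_j)_{j\in J}:S\to\C^J.$$
If $v\in\Sigma$, then every component of $v|_{M'}$ is a critical point of $F_\varepsilon$. By Proposition~\ref{forms}(3) the product $\zeta_j\cdot(\alpha_j-\theta\zeta_j)$ vanishes on $\Sigma$. Since $\Sigma$ is irreducible, $\alpha_j=\theta\zeta_j$ on $\Sigma$ for all $j\in J$. Thus $\Sigma\subset\ker(\alpha-\theta\zeta)$ and
$$\rank(\alpha-\theta\zeta)\le\beta.$$

We claim that $\rank\zeta>\beta$. Assume the contrary. Then the cone $\Sigma\cap\ker\zeta$ has dimension at least $d-2\beta$. The classes $v\in S$ such that $v|_M=\sum t_je_j$ has fewer than $r-3\beta$ nonzero coefficients form a finite union of linear subspaces. The dimension of each of them is less than
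$$(d-r+\beta)+(r-3\beta)=d-2\beta.$$
So some $v\in\Sigma\cap\ker\zeta$ has at least $r-3\beta$ nonzero coefficients $t_j$. For this class $\zeta_j(v)=0$ for all $j=1,\dots,r$. By Proposition~\ref{forms}(3) we obtain $\rho_{M'}(v|_{M'})\le(2k+2)r$. Now (\ref{rank1}) and (\ref{rank2}) give
$$4k(r-3\beta)\le(2k+2)r+2\beta,$$
that is, $(2k-2)r\le(12k+2)\beta$. This is impossible for $k\ge2$ and $\beta\le r/20$. The claim is proven.

Let $P\simeq W$ be the complex from Proposition~\ref{nerve} and let $T$ be the number of its simplices. The subspace $E$ is defined by $4kr$ linear equations, namely $a(x_i)=z$ and $b(x_i)=a(y_i)=b(y_i)=0$ in each of the $r$ summands. Each equation is the vanishing on a coordinate sphere of $M$ or on a difference of two such spheres. The functions $\alpha_j$ and $\zeta_j$ are evaluations on coordinate spheres of $M'$. All these homology classes are represented in $P$ by cycles of norm at most $\Lambda=\Lambda(n)$. By (\ref{growth}) and Lemma~\ref{pencil},
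$$2^{k-1}-1\le\log_2\theta\le2T+5kr\log_2(2\Lambda).$$
Finally, $T\ge b_2(W)\ge(4k+1)r-\beta\ge kr$. Therefore $2^k\le C(n)T$, and the theorem follows.
\end{proof}

\begin{cor}\label{exp}
For every $n\ge6$ there is $c>0$ such that for all large $V$ there are diffeomorphic closed simply connected $n$-manifolds of bounded geometry and volume at most $V$ for which every $h$-cobordism, and even every rational homology cobordism, has size at least $2^{cV}$.
\end{cor}
\begin{proof}
Take $r=1$ and $k=\lfloor V/C\rfloor$.
\end{proof}

\begin{cor}\label{handles}
For every $n\ge6$ there are $c>0$ and pairs $M_r$, $M_r'$ of diffeomorphic closed simply connected $n$-manifolds of bounded geometry and volume at most $V_r$, $V_r\to\infty$, with the following property. For every $p$ and all sufficiently large $r$, each cobordism between $M_r$ and $M_r'$ of size at most $V_r^p$ has at least $cV_r/(\log V_r)^2$ handles.
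\end{cor}
\begin{proof}
Take $k=\lceil(\log_2r)^2\rceil$ and $V_r=Crk$. Then $2^k$ grows faster than any power of $V_r$. Hence for large $r$ such a cobordism has $\beta(W)>r/20$.
\end{proof}

REMARK. In the triangulated case we did not use that $W$ is a manifold. The bound holds for every finite simplicial complex $W$ that contains the two triangulations and satisfies $\beta(W)\le r/20$.

\section{Cobordisms of manifolds with the second Betti number three}\label{three}

Let $N=a^2-2b^2$ be the norm on $R$. For $k\ge2$ and $\delta\in\{0,1\}$ we consider the sublattice
$$L_\delta=\{a+b\sqrt2\in R\mid b\equiv\delta\,2^{k-1}a\pmod{2^k}\}.$$
Both sublattices have index $2^k$ in $R$ and contain $2^kR$, and $L_0=\Z+2^kR$.

\begin{lem}\label{pell}
(1) There is an isomorphism $L_0\to L_1$ that preserves $N$.

(2) If $\phi:L_0\to L_1$ is an isomorphism and $N\circ\phi$ is proportional to $N$, then $|a(\phi(1))|\ge2^{2^{k-1}-1}$.
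\end{lem}
\begin{proof}
Write $\varepsilon^j=a_j+b_j\sqrt2$. Since $N(\varepsilon^j)=\pm1$, all $a_j$ are odd. The identities $b_{j+1}=a_j+b_j$ and $b_{2j}=2a_jb_j$ show that $b_j$ and $j$ are divisible by the same powers of 2. Therefore $\varepsilon^j\in L_1$ if and only if $j\equiv2^{k-1}\pmod{2^k}$.

(1) Let $j=2^{k-1}$. Then $\varepsilon^jL_0=\Z\varepsilon^j+2^kR\subset L_1$, and equality holds because the indices agree. Since $j$ is even, $N(\varepsilon^j)=1$.

(2) Extend $\phi$ linearly to $\Q(\sqrt2)$ and put $u=\phi(1)$. The map $u^{-1}\phi$ preserves $N$ and fixes 1. So it is the identity or the conjugation. Both preserve $L_0$, and hence $uL_0=L_1$. Comparing the indices we get $|N(u)|=1$. Thus $u\in L_1$ is a unit of $R$, that is, $u=\pm\varepsilon^j$ with $j\equiv2^{k-1}\pmod{2^k}$. It remains to apply (\ref{growth}).
\end{proof}

\begin{thm}\label{main2}
For every $n\ge6$ there are $C,c>0$ such that for every $k\ge2$ there are diffeomorphic closed simply connected $n$-manifolds of bounded geometry with $H^2\cong\Z^3$ and volume at most $Ck$ for which every $h$-cobordism has size at least $c\,2^k$.
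\end{thm}
\begin{proof}
Consider the system in the variables $w_0,a,s,t_1,w_1,\dots,t_k,w_k$ with the cubic polynomial $w_0a^2-2w_kt_k^2$ and the linear forms
$$t_1-2s-\delta a,\qquad t_{i+1}-2t_i\quad(1\le i<k),\qquad w_{i+1}-w_i\quad(0\le i<k).$$
Its width is bounded by an absolute constant. We put $w=w_0$ and $b=t_k$. Then its lattice is $\Z\oplus L_\delta$ with the form $w(a^2-2b^2)$. Let $M_\delta$ be the manifold given by Proposition~\ref{realize}. By Lemma~\ref{pell}(1), $M_0$ and $M_1$ are diffeomorphic.

An $h$-cobordism $W$ induces an isomorphism $\phi$ of their integral cohomology rings. By Proposition~\ref{realize}(3), the quadratic forms $v\mapsto\langle v^2,h\rangle$, $h\in H_4(M_\delta;\Q)$, are exactly the rational linear combinations of $N$, $wa$, and $wb$. The isomorphism $\phi$ respects these spaces of forms. Since $N$ is irreducible over $\Q$, such a combination is a product of two rational linear forms if and only if the coefficient of $N$ is zero. The common factor of these products is $w$. Hence $\phi$ respects the hyperplanes $w=0$. So it restricts to an isomorphism $L_0\to L_1$, and $N\circ\phi$ is proportional to $N$ on $L_0$.

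Let $P\simeq W$ be the complex from Proposition~\ref{nerve}, with $T$ simplices. Let $S\subset H^2(W;\C)$ be the annihilator of the coordinate spheres of $w$ and $b$ in $M_0$. It is the line spanned by the class that restricts to $1\in L_0$. Let $\zeta$ and $\alpha$ be the evaluations on the coordinate spheres of $a$ in $M_0$ and in $M_1$ respectively. On $S$ we have $\zeta\ne0$ and $\alpha=a(\phi(1))\,\zeta$. Lemmas~\ref{pell} and~\ref{pencil} give
$$2^{2^{k-1}-1}\le|a(\phi(1))|\le4^T(2\Lambda)^3$$
with $\Lambda=\Lambda(n)$. Therefore $2^k\le C(n)T$.
\end{proof}

\begin{question}
For $n\ge6$, can any two $h$-cobordant simply connected $n$-manifolds of bounded geometry and volume at most $V$ be joined by an $h$-cobordism of size at most $\exp(V^{C(n)})$? Does a polynomial size suffice for $n=4$ and $n=5$?
\end{question}

\end{document}
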